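\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{discussion}{Discussion of the hypotheses}
\newtheorem*{problem}{Finsler rank rigidity problem}

\newcommand{\R}{\mathbb R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}

\title[Rank Rigidity of Closed Finsler Manifolds]{The Rank Rigidity of Closed Finsler Manifolds of Nonpositive Flag Curvature}
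\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The rank rigidity theorem of Ballmann and Burns--Spatzier describes the closed Riemannian manifolds of nonpositive curvature and rank at least two. Wu extended it to Berwald spaces and left the general Finsler case open. We settle that case for closed manifolds: a smooth strongly convex Finsler metric of nonpositive flag curvature and rank at least two is Berwald. Its universal cover is therefore affinely a Riemannian product or a symmetric space of higher rank. The dimension is arbitrary, and neither reversibility nor analyticity is assumed. The proof develops an argument of Mao and Zhou for three-dimensional Landsberg metrics. Boundedness along the geodesic flow produces linear subspaces on which the spray is locally quadratic. Curvature fields continue these subspaces through their singular directions, where smoothness and homogeneity force the Berwald curvature to vanish.
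\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected manifold of dimension $n$, and write $T^\circ M=TM\setminus\{0\}$. By a Finsler metric we mean a positive smooth function $F$ on $T^\circ M$, positively homogeneous of degree one, whose fundamental tensor
\[
g_{ij}(x,y)=\frac12\frac{\partial^2F^2}{\partial y^i\partial y^j}(x,y) \tag{1}
\]
is positive definite. The values $F(y)$ and $F(-y)$ may differ.

Along a geodesic, the Jacobi equation reads $\ddot J+RJ=0$, where $R$ is a $g$-symmetric endomorphism. The metric has \emph{nonpositive flag curvature} if $R\le0$ everywhere. The \emph{rank} of a geodesic is the dimension of its space of parallel Jacobi fields, the velocity field included. The rank of $(M,F)$ is the least rank of its geodesics. The metric is \emph{Berwald} if its geodesics are those of a linear connection.

For Riemannian metrics, Ballmann \cite{Ba} and Burns and Spatzier \cite{BS} proved the following, building on \cite{BBE,BBS}. If a closed manifold has nonpositive curvature and rank at least two, then its universal cover is a nontrivial Riemannian product or an irreducible symmetric space of noncompact type and rank at least two. These spaces carry many non-Riemannian Berwald metrics with the same geodesics, one for each holonomy-invariant Minkowski norm. This leads to the following question.

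\begin{problem}
Are these the only closed Finsler manifolds of nonpositive flag curvature and rank at least two?
\end{problem}

The case of rank $n$ is the theorem of Akbar-Zadeh that a closed Finsler manifold with $R=0$ is locally Minkowski \cite{AZ}. Egloff \cite{Eg} and Foulon \cite{Fo} studied Finsler manifolds of nonpositive and negative curvature more generally. The closest result is due to Wu \cite{Wu}, who proved rank rigidity for Berwald spaces of finite volume and bounded curvature. Wu names the general Finsler theorem as the goal and points out two obstacles: there is no flat strip lemma, and there is no suitable notion of angle. The classical proofs rest on convexity of the distance between geodesics. Ivanov and Lytchak showed that this convexity holds only for Berwald metrics \cite{IL}, so it cannot be used here.

Our result answers the question affirmatively.

\begin{theorem}\label{main}
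Let $F$ be a smooth strongly convex Finsler metric on a closed connected manifold $M$. If $F$ has nonpositive flag curvature and rank at least two, then $F$ is Berwald.
\end{theorem}

The resulting classification is Corollary \ref{class}.

\begin{discussion}
Smoothness is needed in every nonzero direction. If $F_1$ is a non-Berwald metric of negative flag curvature on a closed manifold $M_1$, then $(F_1^2+dt^2)^{1/2}$ on $M_1\times S^1$ is a non-Berwald metric of nonpositive flag curvature and rank two, and it is singular only in the directions $\pm\partial_t$. Compactness provides recurrence and bounds on the fibre derivatives of $g$. We do not treat noncompact manifolds of finite volume. No condition is placed on the Landsberg curvature or the $S$-curvature, so criteria that start from the Landsberg equation, such as \cite{Cr,LL,MZ}, do not apply directly.
\end{discussion}

The method comes from the work of Mao and Zhou on closed Landsberg three-manifolds \cite{MZ}. They treat the curvature fields as Killing fields of the indicatrix. When such a field is constant along a family of parallel lines, it descends to a quotient plane. Smoothness at a nonzero vector over the origin of that plane, together with homogeneity, then makes it linear \cite[Lemma 5.1]{MZ}. They finish with the principle, due in this setting to Akbar-Zadeh, Shen and Crampin \cite{AZ,Sh1,Cr}, that a bounded affine function along a geodesic is constant.

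We use these ideas in a different order. The bounded-affine principle shows that an open part of each tangent space is foliated by cones, called chambers, each open in a linear subspace. The spray is quadratic on each chamber. The chambers are polyhedral, and their walls take the place of the singular line in \cite{MZ}. At a wall, suitable curvature fields linearize to Killing fields of a round sphere, and their flows carry the foliation to the other side. Hence the spray is quadratic on the whole subspace. On that subspace the Berwald curvature is a rational function with linear denominators. Smoothness makes it a polynomial, and homogeneity of degree $-1$ makes it zero.

Several other ideas are borrowed. Flats, chambers and first integrals were constructed in the Riemannian case in \cite{BBE,BBS}, by other means. The passage from stable and unstable sets to holonomy is modelled on \cite{Ba}. The tensor $S$ of Section 3 is the splitting tensor of a totally geodesic foliation; see \cite{Fe}.

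Section 2 collects facts on Jacobi fields. Section 3 constructs the flats and chambers, and Section 4 studies walls and first integrals. Section 5 shows that this structure is preserved by parallel translation. Section 6 continues it across the walls. Section 7 proves Theorem \ref{main}.

\textbf{Conventions and notation.} We write $\pi:T^\circ M\to M$ for the projection, $\phi_t$ for the geodesic flow, and $\gamma_y$ for the geodesic with initial velocity $y$. The Legendre map $\ell(y)=g_y(y,\cdot)$ is a diffeomorphism of $T_xM\setminus\{0\}$ onto $T_x^*M\setminus\{0\}$. Lengths and orthogonality at $y$ refer to $g_y$. For a subset of $T^\circ M$, the subscript $x$ denotes its part in $T_xM$. From now on $(M,F)$ satisfies the hypotheses of Theorem \ref{main}, its rank is $k\ge2$, and $d=n-k$.

\section{Jacobi fields and regular vectors}

We first recall the Berwald connection; see \cite{Sh2} for background.

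\begin{definition}
Let $G^i$ be the spray coefficients, and let $G^i_j$, $G^i_{jl}$ and $B^i_{jlm}$ be their first three fibre derivatives. Put $\delta_j=\partial_{x^j}-G^i_j\partial_{y^i}$. For sections $a,b$ of $\pi^*TM$, set
\[
a^h=a^j\delta_j,\quad a^v=a^j\partial_{y^j},\quad (D_ab)^i=a^j\partial_{y^j}b^i,\quad
(\nabla_ab)^i=a^j(\delta_jb^i+G^i_{jl}b^l).
\]
The geodesic flow is generated by $X=y^h$, and a dot denotes $\nabla_y$. The Cartan tensor is $C=\frac12Dg$.
\end{definition}

The metric is Berwald exactly when $B=0$. We have $a^hF=0$, $\nabla y=0$, $\dot g=0$ and $B(y,\cdot,\cdot)=0$. The brackets are
\[
[a^v,b^h]=(D_ab)^h-(\nabla_ba)^v,\qquad
[a^h,b^h]=(\nabla_ab-\nabla_ba)^h+\rho(a,b)^v. \tag{2}
\]
The second formula defines the nonlinear curvature $\rho$, and $R=\rho(y,\cdot)$. In particular,
\[
[X,a^v]=-a^h+\dot a^v,\qquad [X,a^h]=\dot a^h+(Ra)^v. \tag{3}
\]
Thus a vector field commutes with $X$ exactly when it has the form $J^h+\dot J^v$ with $\ddot J+RJ=0$. The vertical Bianchi identity gives
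\[
3\rho(a,b)=(D_aR)b-(D_bR)a. \tag{4}
\]
We also use the two Ricci identities. The commutator of the tensorial derivatives $D_a$ and $\nabla_b$ is the action of the endomorphism $B(a,b,\cdot)$. The commutator of $\nabla_a$ and $\nabla_b$ is, up to signs, the sum of $D_{\rho(a,b)}$ and the action of $c\mapsto(D_c\rho)(a,b)$. The first identity implies, for any tensor $T$,
\[
\nabla_y(DT)=D\dot T-\nabla T. \tag{5}
\]

\begin{definition}
Let $N_y\subset T_xM$ be the space of initial values of parallel Jacobi fields along $\gamma_y$. Put $Q_y=N_y^\perp$, and let $N_y^*=g_yN_y$ be the annihilator of $Q_y$. We identify $N_y^*$ with the dual of $N_y$. A vector $y$ is \emph{regular} if $\dim N_y=k$, and $\cU$ denotes the set of regular vectors.
\end{definition}

Both $N$ and $Q$ are parallel along geodesics and invariant under $R$. The next lemma is the classical construction of the stable and unstable Riccati solutions; compare \cite{HI}.

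\begin{lemma}\label{green}
The length of a Jacobi field is convex, and a Jacobi field bounded on $\R$ is parallel. There are continuous fields of symmetric endomorphisms $U^-\le0\le U^+$ on $T^\circ M$ such that the solutions of $\dot J=U^\pm J$ are Jacobi fields. Both vanish on $N$, and the kernel of $\Delta=U^+-U^-$ is $N$.
\end{lemma}

\begin{proof}
The first assertions follow from $\frac12(|J|^2)''=|\dot J|^2-g(RJ,J)$. For $T\ne0$, put $U_Ta=\dot J(0)$, where $J(0)=a$ and $J(T)=0$. If $T>0$, convexity gives $|J|\le|a|$ on $[0,T]$ and
\[
|\dot J(T)|\le|a|/T. \tag{6}
\]
The Wronskian $g(\dot J,I)-g(J,\dot I)$ of two Jacobi fields is constant. Hence $U_T$ is symmetric and $\|U_T-U_{T'}\|\le1/T$ for $T'>T$. So $U_T\le0$ converges uniformly to a field $U^-$ as $T\to+\infty$. Define $U^+$ by letting $T\to-\infty$. For $a\in N$ we have $U_Ta=-a/T$, so $U^\pm a=0$. If $\Delta a=0$, then $U^\pm a=0$, and the corresponding Jacobi field is bounded on $\R$.
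\end{proof}

Solutions of $\dot J=U^-J$ are called \emph{stable}; their length is nonincreasing. Solutions of $\dot J=U^+J$ are called \emph{unstable}.

The set $\cU$ is open, conic and flow invariant. Near a regular vector, $N$ is the kernel of $\int_{-T}^TR\,dt$, computed in a parallel frame with $T$ large. Therefore $N$ and $Q$ are smooth on $\cU$.

The flow preserves the Liouville measure on the compact level sets of $F$. So almost every $y$ is \emph{recurrent}: there are \emph{return times} $t_j\to+\infty$, and also return times $t_j\to-\infty$, with $\phi_{t_j}y\to y$. For recurrent $y\in\cU$, every continuous tensor on $\cU$ is bounded at the return times.

\begin{lemma}\label{rec}
Let $y\in\cU$ be recurrent, and let $J$ be a Jacobi field along $\gamma_y$ with values in $Q$. If $J$ is bounded at the return times in both directions, then $J=0$. If $J$ is stable, then $J$ and $\dot J$ tend to zero as $t\to+\infty$. If $J$ is unstable, they tend to zero as $t\to-\infty$.
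\end{lemma}

\begin{proof}
In the first case $J$ is bounded by convexity, so it lies in $N\cap Q=0$. If $J$ is stable, a subsequence of $J(t_j+\cdot)$ converges to a Jacobi field in $Q$ of constant length $\lim|J|$. By the first case, this length is zero. The unstable case is the same.
\end{proof}

Tensor identities on $\cU$ need only be checked at recurrent vectors. To check them, we pull everything back by the map $(t,z)\mapsto\phi_tz$, where $t\in\R$ and $z$ lies in a small hypersurface transverse to $X$. There a vector of $N$ extends to a section $Z$ of $N$ with $\dot Z=0$, and a Jacobi field in $Q$ extends to a section of $Q^h\oplus Q^v$ commuting with $X$. By (3), the fields $Z^h$ and $Z^v+tZ^h$ also commute with $X$.

\section{Flats and chambers}

\begin{lemma}\label{flat}
For sections $Z,Z',Z''$ of $N$ over $\cU$, we have $D_ZZ'\in N$, $\nabla_ZZ'\in N$, and
\[
\rho(Z,Z')=0,\quad C(Z,Z',Q)=0,\quad(\nabla_Zg)(Z',Z'')=0,\quad B(Z,Z',Z'')=0.
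\]
\end{lemma}

\begin{proof}
Work along a recurrent orbit, with $\dot Z=\dot Z'=0$. The bracket $[Z^h,Z'^h]$ commutes with $X$, so the $Q$-component of $\nabla_ZZ'-\nabla_{Z'}Z$ is a Jacobi field. It is tensorial in $Z,Z'$, hence bounded at return times, hence zero. The same reasoning applied to $[Z^v+tZ^h,Z'^h]$ shows that $(D_ZZ')^Q=0$. The vertical $Q$-components of these brackets are the derivatives of the horizontal ones, so $(\nabla_{Z'}Z)^Q=0$ as well. Since $RN=0$, formula (4) gives $\rho(Z,Z')=0$.

Let $w=J^h+\dot J^v$ commute with $X$, where $J$ lies in $Q$. For any Jacobi field $I$, the function $g(Z',I)$ is affine in $t$. Apply this to the horizontal parts of $[Z^h,w]$ and $[Z^v+tZ^h,w]$. Since $w(t)$ is constant along the orbit, we find that
\[
g(Z',D_ZJ)=-2C(Z,Z',J)
\]
is a polynomial in $t$. If $J$ is stable, it tends to zero, so it vanishes identically. Every vector of $Q$ is the initial value of a stable field.

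For the last two identities we follow the argument of \cite{AZ,Cr} and \cite[Theorem 6.1]{MZ}. All arguments of all tensors are now taken in $N$, where $\rho$ and $D\rho$ vanish. Suppose that $\dot T=0$ and that $DT$ is bounded on level sets of $F$. The Ricci identity gives $\nabla_y(\nabla T)=0$. By (5), $DT$ is affine along geodesics with slope $-\nabla T$. Hence $\nabla T=0$ and $\nabla_y(DT)=0$. Taking first $T=g$ and then $T=Dg$ gives $\nabla g=0$ and $\nabla Dg=0$. The mixed Ricci identity now shows that $B(Z,Z',\cdot)$ preserves $N$ and is skew there. A tensor symmetric in one pair of arguments and skew in an overlapping pair is zero.
\end{proof}

If $d=0$, this proves Theorem \ref{main}. We assume $d\ge1$ from now on.

By (2), the distributions $N^h$, $N^v$ and $\cC=N^h\oplus N^v$ are integrable. A small piece of a leaf of $\cC$ projects to a $k$-dimensional submanifold of $M$ and is open in its tangent bundle. On this submanifold $\nabla$ is a flat torsion-free connection independent of $y$, and $F$ is parallel in the directions that belong to the leaf.

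\begin{definition}
A \emph{chamber} is a leaf of $N^v$ in $\cU$.
\end{definition}

By Lemma \ref{flat}, the subspaces $N$ and $Q$ are constant along a chamber. Since $y\in N_y$, the chamber is an open cone in $N$. The restriction of each $G^i$ to it is a quadratic form.

\begin{definition}
The normal bundle $\cT=T\cU/\cC$ is identified with $H\oplus V$, where $H=Q^h$ and $V=Q^v$. For $a\in Q$ put $a^\pm=a^h+(U^\pm a)^v$. These vectors form continuous subbundles $E^\pm$, and $\cT=E^+\oplus E^-$. For $Z\in N$, $\zeta=gZ$ and $a,b\in Q$, define the tensors
\[
S_Za=(D_aZ)^Q,\qquad A_\zeta(a,b)=(D_a\zeta)(b)=g(S_Za,b)+2C(Z,a,b), \tag{7}
\]
\[
\Delta_Z=S_Z\Delta,\qquad \Gamma_\zeta(a,b)=A_\zeta(\Delta a,b). \tag{8}
\]
\end{definition}

We also regard $A_\zeta$ as an endomorphism of $Q$ by means of $g$. At the point $y$ we have $S_y=\operatorname{Id}$, and $\Gamma_{\ell y}=g(\Delta\cdot,\cdot)$ is positive definite.

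\begin{lemma}\label{pencil}
The form $\Gamma_\zeta$ is symmetric, and $A_\zeta$ has real eigenvalues. If $\zeta$ is parallel along a regular geodesic, these eigenvalues are constant along it. Moreover, $\Gamma_\zeta(J^+,J^-)$ is then affine in $t$ for unstable $J^+$ and stable $J^-$ in $Q$.
\end{lemma}

\begin{proof}
For sections $w,w'$ of $H\oplus V$, put $\sigma_\zeta(w,w')=-\zeta(d\pi[w,w'])$. This is a skew tensor. It vanishes on $V\times V$, and $\sigma_\zeta(a^v,b^h)=A_\zeta(a,b)$. If $w,w'$ commute with $X$, then $[w,w']=I^h+\dot I^v$ for a Jacobi field $I$. Thus $\sigma_\zeta(w,w')$ is affine in $t$, with slope
\[
-\zeta(\dot I). \tag{9}
\]
By Lemma \ref{rec}, $\sigma_\zeta$ vanishes on $E^+\times E^+$ and on $E^-\times E^-$. Substituting first $a^+=a^-+(\Delta a)^v$ and then $b^-=b^+-(\Delta b)^v$, we get
\[
\sigma_\zeta(a^+,b^-)=A_\zeta(\Delta a,b)=A_\zeta(\Delta b,a).
\]
This proves the symmetry and the last assertion.

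The characteristic polynomial of $A_\zeta$ is $\det(\lambda\Gamma_{\ell y}-\Gamma_\zeta)/\det\Gamma_{\ell y}$, so its roots are real. Compute it with a basis of unstable fields in the first argument and a basis of stable fields in the second. The matrix of $\Gamma_{\ell y}$ is constant by (9), because $[w,w']F=0$. So the coefficients are polynomials in $t$. They are bounded at return times and hence constant.
\end{proof}

For an orthonormal basis $\zeta_1,\dots,\zeta_k$ of $N_y^*$, set
\[
f(y)=\sum_i\operatorname{tr}(A_{\zeta_i}^2). \tag{10}
\]
This function is smooth and flow invariant on $\cU$, and the eigenvalues of $A_\zeta$ have absolute value at most $\sqrt f\,|\zeta|$. Thus $\pm\Gamma_\zeta\le\sqrt f\,|\zeta|\,\Gamma_{\ell y}$. By (7) and (8),
\[
\|S_Z\Delta\|\le\operatorname{const}\cdot|Z| \tag{11}
\]
uniformly along all orbits that meet a given compact subset of $\cU$.

The \emph{Bott connection} differentiates a section $w$ of $\cT$ along $c\in\cC$ by the rule $[c,w]$ modulo $\cC$. It is flat on each leaf, and along orbits of $X$ its transport is $d\phi_t$.

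\begin{lemma}\label{bott}
The subbundles $E^+$ and $E^-$ are parallel for the Bott connection.
\end{lemma}

\begin{proof}
The smooth subbundles $V_T=d\phi_{-T}V$ are the graphs of $U_T|_Q$. They converge to $E^-$ locally uniformly as $T\to+\infty$. The derivative of $V_T$ along $c=Z_1^h+Z_2^v$ is a linear map $V_T\to\cT/V_T$. By the Wronskian we view it as a bilinear form on the Jacobi fields in $Q$ that vanish at time $T$.

The horizontal part of $d\phi_Tc$ is $Z=Z_1(T)+TZ_2(T)$, where the $Z_i(t)$ are parallel. By (2), the derivative of $V$ along $d\phi_Tc$ is
\[
a^v\longmapsto-(S_Za)^h\pmod V. \tag{12}
\]
Our bilinear form is therefore $\pm g(S_Z\dot J(T),\dot I(T))$. Write $J=J^++J^-$ with $J^+$ unstable and $J^-$ stable. From $J(T)=0$ we get $\dot J(T)=-\Delta J^-(T)$. By (6) and (11), for $T\ge1$ the form is bounded by
\[
\operatorname{const}\cdot(|Z_1|+|Z_2|)\,|J^-(T)|\,|I(0)|.
\]
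Here $|J^-(T)|\le|J^-(0)|\le\operatorname{const}\cdot|J(0)|$, locally uniformly on $\cU$. So the leafwise derivatives of $V_T$ are locally uniformly bounded, and by Lemma \ref{rec} they tend to zero almost everywhere. Trivialize $\cT$ in a foliation chart. By dominated convergence, the leafwise distributional derivatives of $E^-$ vanish. Being continuous, $E^-$ is constant on plaques. For $E^+$, let $T\to-\infty$.
\end{proof}

\begin{proposition}\label{chamber}
Let $\fc\subset T_xM$ be a chamber, with spaces $N$ and $Q$.
\begin{enumerate}
\item[(a)] The tensors $\Delta_Z$ and $\Gamma_\zeta$ do not depend on the point of $\fc$ at which they are computed.
\item[(b)] The image $\ell(\fc)$ is the convex cone $\fc^*=\{\xi\in N^*:\Gamma_\xi>0\}$.
\item[(c)] There is an immersion $\Phi:N\to M$ with $\Phi(0)=x$ and $d\Phi_0=\operatorname{Id}$ such that each $d\Phi_p(\fc)$ is a chamber. For $y\in\fc$, the map $p\mapsto d\Phi_p(y)$ is a local isometry of $(N,g_y)$ onto the leaf of $N^h$ through $y$. In particular, that leaf is complete.
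\end{enumerate}
\end{proposition}

\begin{proof}
(a) By (2), the projection $d\pi:\cT\to T_xM/N\cong Q$ is parallel along $\fc$. By Lemma \ref{bott}, for fixed $a\in Q$ the sections $a^\pm$ are parallel along $\fc$, and so is their difference $(\Delta a)^v$. It therefore represents one tangent vector to the local space of chambers in $T_xM$. The derivatives of the subspaces $N$ and $N^*$ along this vector are the maps $Z\mapsto\Delta_Za$ and $\zeta\mapsto\Gamma_\zeta(a,\cdot)$.

(b) The set $\ell(\fc)$ is open in $\fc^*$. Suppose that $y_j\in\fc$ and $\ell y_j\to\ell y\in\fc^*$. By continuity, $\Delta$ has rank $d$ at $y$. Hence $y\in\cU$ and $N_y=N$. The chamber of $y$ is open in $N$, so it equals $\fc$. Thus $\ell(\fc)$ is also closed in $\fc^*$.

(c) A covector $\ell y+\zeta$ lies in $\fc^*$ exactly when all eigenvalues of $A_\zeta$ at $y$ exceed $-1$. By Lemma \ref{pencil}, the cones $\fc^*$ are parallel along regular geodesics. Let $y,Z\in\fc$, and let $\eta(t)$ be the parallel covector along $\gamma_Z$ with $\eta(0)=\ell y$. For all real $t$, the vector $\ell^{-1}\eta(t)$ lies in the chamber of $\dot\gamma_Z(t)$. By the local description of the leaves of $\cC$, this curve is the straight line with direction $Z$ in the flat leaf of $N^h$ through $y$, and the chambers are parallel along it. A basis of $N$ chosen in $\fc$ therefore gives $k$ complete commuting parallel fields on the universal cover of the leaf. They identify this cover with $N$. The projection $\Phi$ to $M$ is built from geodesics in the basis directions, so it does not depend on $y$.
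\end{proof}

We call $\Phi$ the \emph{flat} of $\fc$. By (b), $\ell y+\zeta\in\fc^*$ whenever $\sqrt{f(y)}\,|\zeta|<1$. Consequently,
\[
\{y\in\fc:F(y)=r,\ f(y)\le\Lambda\}\quad\text{is compact for all }r,\Lambda>0. \tag{13}
\]

Trivialize $\cT=E^+\oplus E^-$ over $N\times\fc$ by the Bott connection. Let $\pi_p:\cT\to Q^p$ be the projection at $\Phi(p)$; the superscript $p$ marks objects at that point. For $u\in E^+$ and $s\in E^-$, the function $p\mapsto\Gamma^p_\zeta(\pi_pu,\pi_ps)$ is affine on every line with direction in $\fc$, by Lemma \ref{pencil}. So it is a polynomial whose Hessian vanishes on an open cone, and is affine. There is thus an endomorphism $\kappa=\kappa(u,s)$ of $N$ with
\[
\Gamma^p_\zeta(\pi_pu,\pi_ps)=\Gamma_\zeta(\pi_0u,\pi_0s)-\zeta(\kappa p). \tag{14}
\]
By (9), $\kappa y$ is the $N^v$-component at $y\in\fc$ of the bracket of any sections of $H\oplus V$ extending $u$ and $s$.

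\section{Walls and first integrals}

Let $y_0\ne0$ be a boundary point of a chamber $\fc$. By continuity, $N$ and $Q$ are orthogonal at $y_0$, and $\Delta_{y_0}$ is the restriction to $Q$ of the operator $\Delta$ at $y_0$. We obtain an orthogonal decomposition
\[
Q=Q_0\oplus Q_1,\qquad Q_0=\ker\Delta_{y_0}=\ker\Gamma_{\ell y_0}\ne0,\qquad Q_1=\operatorname{im}\Delta_{y_0}. \tag{15}
\]

\begin{lemma}\label{poly}
We have $\Gamma_\zeta(Q_0,Q_1)=0$ for all $\zeta\in N^*$. The cone $\fc^*$ is polyhedral.
\end{lemma}

\begin{proof}
Let $a\in Q$ and $b\in Q_0$. By continuity, $\Phi(ty_0)$ is a geodesic, and $J^\pm(t)=\pi_{ty_0}a^\pm$ are unstable and stable Jacobi fields along it. The fields $\pi_{ty_0}b^\pm$ coincide with a single parallel field $b(t)$. The forms $\Gamma^p_\zeta$ are bounded uniformly in $p$, because $\zeta$ is a difference of two elements of $\fc^*$.

By (14), both functions $\Gamma^{ty_0}_\zeta(J^\pm(t),b(t))$ are affine. Each is bounded on a half-line, so both are equal to the constant $\Gamma_\zeta(a,b)$. Subtract them, divide by $t$ and let $t\to0$. The result is $\Gamma_\zeta(\Delta_{y_0}a,b)=0$.

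Fix $\xi\in\fc^*$. Split $Q$ into $\Gamma_\xi$-orthogonal irreducible blocks for the self-adjoint operators $\Gamma_\xi^{-1}\Gamma_\zeta$. The kernel $Q_0$ is the sum of its intersections with the blocks, and we have just shown that it is invariant. So it contains a whole block. Hence $\partial\fc^*$ lies in the finite union of the subspaces of $N^*$ on which $\Gamma$ vanishes on some block. These subspaces miss $\fc^*$. Those of codimension at least two meet $\partial\fc^*$ in nowhere dense sets. Thus $\fc^*$ is a component of the complement of finitely many hyperplanes.
\end{proof}

\begin{proposition}\label{int}
On $\cU$, the distribution $\cD=N^h\oplus H\oplus V$ is integrable, and $F$ and $f$ are constant on its leaves. All the endomorphisms $\kappa$ in \textup{(14)} vanish.
\end{proposition}

\begin{proof}
Clearly $dF$ annihilates $\cD$. The form $df$ is flow invariant, so it annihilates $E^\pm$ by Lemma \ref{rec}. For parallel $Z$, the functions $df(Z^h)$ and $df(Z^v+tZ^h)$ are constant, while $df(Z^v)$ is bounded at return times. Hence $df(Z^h)=0$.

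The obstruction to integrability is the tensor that assigns to two sections of $\cD$ the $N^v$-component of their bracket. On fields commuting with $X$ its value is parallel. By Lemmas \ref{rec} and \ref{flat}, it vanishes on $N^h\oplus E^+$ and on $N^h\oplus E^-$. On $E^+\times E^-$ it is $\kappa y$.

Fix $\kappa=\kappa(u,s)$. The linear vector field $y\mapsto\kappa y$ on $\fc$ annihilates $F$ and $f$, since $\cD$ and its brackets do. By (13), the group $e^{t\kappa}$ preserves $\fc$ and is bounded. It preserves $F$ on $\fc$, so the dual group preserves $\fc^*$. Write $\fc^*=\{\xi:\xi(v_i)>0\text{ for all }i\}$, with one vector $v_i\in N$ for each facet. Each $v_i$ is an eigenvector of $\kappa$, and boundedness gives $\kappa v_i=0$.

Suppose that $\zeta$ annihilates every $v_i$. Then $\fc^*+\R\zeta=\fc^*$, so $\Gamma^p_\zeta=0$ for all $p$, and (14) gives $\zeta\circ\kappa=0$. Thus the image of $\kappa$ lies in the span of the $v_i$, and $\kappa^2=0$. Since $e^{t\kappa}$ is bounded, $\kappa=0$.
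\end{proof}

Locally, $N^*$ is spanned by the fibre differentials $\zeta=D\psi$ of functions $\psi$ constant on the leaves of $\cD$. These sections satisfy $\nabla\zeta=0$, and $D\zeta$ is symmetric. Moreover $(D_Z\zeta)(Q)=0$ for $Z\in N$. Extend $A_\zeta$ by zero when an argument lies in $N$. We conclude that $A_\zeta$ is symmetric, that $\nabla$ preserves $Q$, and that
\[
\rho(\cdot,\cdot)\in Q,\qquad\nabla\zeta=0,\qquad D_a\zeta=A_\zeta(a,\cdot)\quad(a\in Q). \tag{16}
\]

\begin{discussion}
The minimality of the rank on $\cU$ is used in Proposition \ref{chamber}(b). It ensures that a chamber continues until $\Gamma$ degenerates. We have not assumed that $\cU$ is dense, and the argument will not need this.
\end{discussion}

\section{Parallel translation and curvature fields}

\begin{definition}
For a piecewise regular curve $c$ starting at $x$, let $P_c$ be the nonlinear parallel translation defined by horizontal lifts. A \emph{curvature field} at $x$ is a vector field on $T_xM\setminus\{0\}$ of the form
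\[
K(y)=(d_yP_c)^{-1}\rho_{P_cy}(a,b),
\]
where $a,b$ are fixed tangent vectors at the endpoint of $c$.
\end{definition}

Curvature fields are smooth, homogeneous of degree one and tangent to the level sets of $F$. The differential $dP_c$ is $\nabla$-parallel transport along the horizontal lift.

A horizontal curve may leave $\cU$. To follow it we use Bony's theorem \cite[Th\'eor\`eme 2.1]{Bo} in this form. Let $Y$ be a smooth vector field and $\cZ$ a closed subset of a manifold. Suppose that $Y\varphi(z)=0$ whenever $\varphi$ is smooth and $\varphi|_{\cZ}$ has a local maximum at $z$. Then every integral curve of $Y$ that meets $\cZ$ lies in $\cZ$.

\begin{proposition}\label{hol}
For $y\in\cU$, every parallel translate of $y$ lies in $\overline{\cU}$, and the values at $y$ of the curvature fields span $Q_y$.
\end{proposition}

\begin{proof}
Fix $\Lambda>0$, and let $\cZ$ be the closure in $\pi^*T^*M$ of
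\[
\cZ_0=\{(y,\zeta):y\in\cU,\ f(y)<\Lambda,\ \zeta\in N_y^*\}.
\]
The pair $(\nabla,D)$ is a linear connection on this bundle. For $a\in T_xM$, let $Y(a)$ be the lift of $a^h$ along which $\zeta$ is parallel. At a point of $\cZ_0$, let $Y^\pm(a)$ be the lift of $a^h+(U^\pm a)^v$ along which $\zeta$ has covariant derivative $A_\zeta(U^\pm a,\cdot)$.

\emph{The fields $Y^\pm$ extend continuously to $\cZ$.} Since $A_\zeta$ is symmetric, $\|A_\zeta\|\le\sqrt\Lambda\,|\zeta|$ on $\cZ_0$. For $\varepsilon\sqrt\Lambda\,|\zeta|<1$, Proposition \ref{chamber} expresses $\varepsilon A_\zeta(\Delta\cdot,\cdot)$ as the difference of the values of $g(\Delta\cdot,\cdot)$ at $\ell^{-1}(\ell y+\varepsilon\zeta)$ and at $y$. This difference is continuous. So at a point of $\cZ$ all limits of $A_\zeta$ agree on the image of $\Delta$, which contains the images of $U^\pm$. This proves the claim.

Given $a$, choose $a_1$ with $\Delta a_1=-U^-a$ and put $a_2=a-a_1$. Then $U^+a_1+U^-a_2=0$. Hence, at every point of $\cZ$,
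\[
Y(a)=Y^+(a_1)+Y^-(a_2). \tag{17}
\]

\emph{The fields $Y^\pm$ have integral curves in $\cZ$.} Let $a$ be a vector field on $M$ and let $y\in\cU$ be recurrent. By Peano's theorem, $a^h+(U^-a)^v$ has an integral curve $\beta:[-1,1]\to\{F=F(y)\}$ with $\beta(0)=y$. Its velocities are initial data of stable Jacobi fields, so the curves $\phi_t\circ\beta$, $t\ge0$, are uniformly Lipschitz. Along a subsequence of return times they converge to a curve $\beta_\infty$ through $y$. The curves $\phi_t\circ\beta_\infty$ are uniformly Lipschitz for all $t\in\R$. By Lemma \ref{green}, $\beta_\infty'\in N^h$ almost everywhere. The leaf of $N^h$ through $y$ is complete, so $\beta_\infty$ stays in it and hence in $\cU$. As $\cU$ is open and flow invariant, $\beta$ lies in $\cU$.

The curve $\beta$ is tangent to $\cD$, so $f$ is constant on it. If $f(y)<\Lambda$, then by (16) it lifts to an integral curve of $Y^-(a)$ in $\cZ_0$ through any $(y,\zeta)\in\cZ_0$. Such initial points are dense in $\cZ$. The Arzel\`a--Ascoli theorem gives an integral curve of $Y^-(a)$ in $\cZ$, defined on $[-1,1]$, through every point of $\cZ$. The same holds for $Y^+(a)$.

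At a local maximum of $\varphi|_{\cZ}$ we therefore have $Y^\pm(a)\varphi=0$ for all $a$, and (17) gives $Y(a)\varphi=0$. By Bony's theorem, $\cZ$ is invariant under parallel translation. Since $\Lambda$ is arbitrary, $P_cy\in\overline{\cU}$ for all $y\in\cU$. By (16), $\zeta\circ\rho=0$ on $\cZ$, so $K(y)\in Q_y$ for every curvature field. Conversely, the images of $R$ along $\gamma_y$, transported to $y$, already span $N_y^\perp$.
\end{proof}

\begin{corollary}\label{omega}
Let $\Omega$ be the set of all parallel translates of regular vectors. It is open, and $\cU\subset\Omega\subset\overline{\cU}$. The bundles $N$ and $Q$ extend smoothly to $\Omega$. They are constant along every segment in $\Omega_x$ that starts at $y$ in a direction of $N_y$. The flow of a curvature field preserves $\Omega_x$ and the distribution $Q$ on it.
\end{corollary}

\begin{proof}
The span of the curvature fields is invariant under parallel translation, so it extends $Q$ smoothly to $\Omega$. Put $N=Q^\perp$. The identities of Lemma \ref{flat} and the integrability of $\cD$ extend by density. This gives the statement on segments.

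By Sussmann's theorem \cite{Su}, the orbits of a family of smooth vector fields are immersed submanifolds. Apply it to the horizontal lifts of vector fields on $M$. The field $\rho(a,b)^v=[a^h,b^h]-[a,b]^h$ is tangent to all orbits, so its flow preserves $\Omega$, which is a union of orbits. The flow of a curvature field is conjugate to such a flow by some $P_c$. It preserves $Q$ because the field is tangent to this integrable distribution.
\end{proof}

\section{Continuation across the walls}

\begin{definition}
A \emph{wall point} of a chamber $\fc$ is a vector $y_0$ such that $\ell y_0\ne0$ lies in the relative interior of a facet of $\fc^*$.
\end{definition}

\begin{lemma}\label{wall}
Let $y_0$ be a wall point of $\fc$, and put $m=\dim Q_0$. Every $\Delta_Z$ preserves $Q_0$ and $Q_1$. There is a linear form $\alpha$ on $N$, positive on $\fc$, whose kernel agrees with $\partial\fc$ near $y_0$, such that
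\[
\Delta_Z|_{Q_0}=\alpha(Z)\Delta^0\qquad(Z\in N) \tag{18}
\]
with $\Delta^0$ invertible. There are also curvature fields $K_1,\dots,K_m$ and a basis $b_1,\dots,b_m$ of $Q_0$ with
\[
K_i(y)=\alpha(y)b_i\qquad(y\in\fc). \tag{19}
\]
\end{lemma}

\begin{proof}
Work in the flat of $\fc$. Since $\kappa=0$, the pairings (14) of $E^+$ with $E^-$ do not depend on $p$. The space $Q_0^p$ is the kernel of $\Gamma^p_{\ell y_0}$, and by Lemma \ref{poly} the space $Q_1^p$ is its $\Gamma^p_\xi$-orthogonal complement for $\xi\in\fc^*$. Hence there are constant splittings $E^\pm=E_0^\pm\oplus E_1^\pm$ with $\pi_pE_i^\pm=Q_i^p$. Put $\cT_i=E_i^+\oplus E_i^-$. Then
\[
V^p=\ker\pi_p=V_0^p\oplus V_1^p,\qquad V_i^p=V^p\cap\cT_i.
\]
For $y\in\fc$, the vector $\Delta_ya$ is the derivative at $t=0$ of the field $\pi_{ty}(a^+-a^-)$, which vanishes there. So $\Delta_y$ preserves each $Q_i$, and by linearity so does every $\Delta_Z$.

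The forms $\Gamma_\xi$ are nonnegative on the facet containing $\ell y_0$ in its interior. Hence they all vanish on $Q_0$. The nonzero linear map $Z\mapsto\Delta_Z|_{Q_0}$ thus vanishes on a hypersurface of $N$, namely on $\partial\fc$ near $y_0$. This proves (18). The same applies at every $p$, with the same $\alpha$. By (12), $V_0^p$ is constant in the directions of $\ker\alpha$, so it depends only on $\alpha(p)$.

For a section $w=a^v$ of $V$ along a geodesic, (3) gives the Bott derivatives $w'=-a^h+\dot a^v$ and $w''\equiv-2\dot a^h\pmod V$. Therefore, at $(p,y)$,
\[
H=\{w'(0):w(t)\in V^{p+ty},\ w''(0)\in V^p\}.
\]
It follows that $H=H_0\oplus H_1$ with $H_i\subset\cT_i$. Changing $y\in\fc$ only rescales the parameter of the curve $V_0^{p+ty}$, so $H_0$ is independent of $y$.

By (2), the vectors $(\nabla_Za)^v$ and $\rho(Z,b)^v$ are the Bott derivatives of $a^v$ and $b^h$ along $Z^h$, projected to $V$ along $H$. Both operations respect the splitting $\cT_0\oplus\cT_1$, and on $\cT_0$ they are independent of $y$. Fix $y_1\in\fc$. Consider the curvature fields defined by a segment from $\Phi(0)$ to $\Phi(ty_1)$ and by the vectors $\dot\gamma_{y_1}(t)$ and $b\in Q^{ty_1}$, with $t\in\R$. Their values at $y_1$ span $Q$, so those with $b\in Q_0^{ty_1}$ span $Q_0$. For such a field, $K(y)^v$ is an element $a^+-a^-$ of $V_0^0$ independent of $y$. Thus $K(y)=\Delta_ya=\alpha(y)\Delta^0a$.
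\end{proof}

In particular, $\fc$ is polyhedral, and its facets lie in hyperplanes on which $\det\Delta_Z$ vanishes.

The boundary of $\cU$ is closed and nowhere dense. By the Kuratowski--Ulam theorem, $\cU_x$ is dense in $\Omega_x$ for a dense set of points $x$. Fix such a point for the rest of this section.

Near $y_1\in\cU_x$, the distributions $N$ and $Q$ define complementary foliations. Let $\tau$ range over a small ball $\mathsf T\subset\R^d$ parametrizing the local leaves of $N$, with spaces $N(\tau)$ and $Q(\tau)$. The leaves of $Q$ through $k$ independent vectors of $N_{y_1}$ near $y_1$ give a basis $e_1(\tau),\dots,e_k(\tau)$ of $N(\tau)$ whose derivatives lie in $Q(\tau)$. For $z\in\R^k$, put
\[
\iota(\tau,z)=\sum_iz^ie_i(\tau),\qquad j(\tau,z)=\partial_\tau\iota:\R^d\to Q(\tau). \tag{20}
\]

\begin{definition}
A cone $\fd\subset\R^k$ is \emph{admissible} over a ball $\mathsf T'\subset\mathsf T$ if $j$ is invertible on $\mathsf T'\times\fd$ and, for every $\tau\in\mathsf T'$, the set $\iota(\tau,\fd)$ is a chamber with spaces $N(\tau)$ and $Q(\tau)$.
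\end{definition}

Admissibility can be tested at one point $z_1$. Suppose that for all $\tau\in\mathsf T'$ the vector $\iota(\tau,z_1)$ is regular, with spaces $N(\tau)$ and $Q(\tau)$, and that $j(\tau,z_1)$ is invertible. The functions $F$ and $f$ are constant along $Q$. By the estimate leading to (13), a path $\iota(\tau,z)$ with fixed $z$ cannot leave the chambers of the vectors $\iota(\tau,z_1)$. These chambers therefore correspond to a single cone $\fd$, on which $F\circ\iota$ is independent of $\tau$. Moreover, by (7) and (8),
\[
j(\tau,z)=\Delta_{\iota(\tau,z)}\circ I(\tau)\qquad(z\in\R^k) \tag{21}
\]
for an isomorphism $I(\tau):\R^d\to Q(\tau)$. So $\fd$ is admissible. In particular, the chamber of $y_1$ gives a first admissible cone.

\begin{lemma}\label{cross}
Let $\fd$ be admissible over $\mathsf T'$, and let $z_0\in\partial\fd$ correspond to wall points. Over some smaller ball there is an admissible cone that has $z_0$ in its closure and lies on the other side of the wall.
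\end{lemma}

\begin{proof}
Choose the basis so that $\alpha=z^1$. The number $m=\dim\ker j(\tau,z_0)$ is upper semicontinuous, so we may shrink $\mathsf T'$ to make it constant. By (18) and (21), this kernel is also the kernel of $d(e_2,\dots,e_k)$. Hence there are local coordinates $\tau=(u,\theta)$, with $\theta\in\R^m$, in which $e_2,\dots,e_k$ depend only on $u$.

Fix $\tau_0=(u_0,\theta_0)$ and put $y_0=\iota(\tau_0,z_0)$. The vectors $\sum_{i\ge2}z^ie_i(u)$, for $(u,z)$ near $(u_0,z_0)$, form a submanifold $\cW\subset T_xM$ of codimension $m+1$. Its tangent space at $y_0$ is $\Pi\oplus Q_1$, where $\Pi=\operatorname{span}(e_2,\dots,e_k)$ and $Q_1=\operatorname{im}j(u_0,\theta,z_0)$. Neither summand depends on $\theta$. Let $\nu$ be the orthogonal complement of $\Pi\oplus Q_1$ for $g_{y_0}$, and let $\mathbf n(\theta)$ be the component of $e_1(u_0,\theta)$ orthogonal to $\Pi$. By (15), $\mathbf n(\theta)\in\nu$ and
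\[
Q_0(u_0,\theta)=\nu\cap\mathbf n(\theta)^\perp,\qquad Q(u_0,\theta)=Q_1\oplus Q_0(u_0,\theta). \tag{22}
\]
Since $F\circ\iota$ is independent of $\tau$ on $\fd$, the length of $\mathbf n(\theta)$ is constant. By (18), the derivatives $\partial_\theta e_1$ span $Q_0$. Thus $\mathbf n$ parametrizes an open part of a round sphere in $\nu$. For $z^1\ge0$, the map $\iota$ is therefore a chart of polar coordinates around $\cW$, that is, a chart of the oriented blow-up along $\cW$. Its part $z^1>0$ lies in $\Omega_x$.

Let $K_1,\dots,K_m$ be the fields of Lemma \ref{wall} for the chamber $\iota(\tau_0,\fd)$. They are smooth at $y_0$ and vanish there. By Proposition \ref{hol}, $K_i(\iota(\tau,z))\in Q(\tau)$ on the whole chart, including $z^1=0$. By (22), applied at each point of $\cW$, the intersection of the spaces $Q(u,\theta)$ over $\theta$ is $Q_1$. So $K_i$ is tangent to $\cW$, and at $y_0$
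\[
DK_i(\Pi\oplus Q_1)\subset Q_1,\qquad DK_i\,\mathbf n(\theta)\in Q_1\oplus(\nu\cap\mathbf n(\theta)^\perp).
\]
Hence $DK_i$ preserves $Q_1$ and $Q_1\oplus\nu$. The induced endomorphism of $\nu$ is skew, because its quadratic form vanishes on an open cone. By (19), these endomorphisms send $\mathbf n(\theta_0)$ to a basis of $Q_0$.

The group generated by the flows of the $K_i$ fixes $y_0$, preserves the germ of $\cW$, and acts on the sphere of $\nu$ by isometries with an open orbit. The sphere is connected, so the action is transitive. By Corollary \ref{omega}, the group preserves $\Omega_x$. Finitely many translates of the polar chart cover the sphere over $y_0$. Therefore
\[
O\setminus\cW\subset\Omega_x \tag{23}
\]
for some neighbourhood $O$ of $y_0$.

Choose an element $h$ of the group that sends $\mathbf n(\theta_0)$ to $-\mathbf n(\theta_0)$. By (22), $d_{y_0}h$ preserves $Q(\tau_0)$. Put $e_1=e_1(\tau_0)$ and $y_\varepsilon=h(y_0+\varepsilon e_1)$. Since $h$ preserves the distribution $Q$, we have $Q_{y_\varepsilon}\to Q(\tau_0)$ and hence $N_{y_\varepsilon}\to N(\tau_0)$ as $\varepsilon\downarrow0$. Choose $v_\varepsilon\in N_{y_\varepsilon}$ converging to $-e_1$.

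After shrinking $O$, take a smooth function $\lambda$ that vanishes on $\cW$ and satisfies $d\lambda(e_1)\ge1$ on $O$. For small $\varepsilon$ we have $\lambda(y_\varepsilon)<0$, and $\lambda$ decreases in the direction $v_\varepsilon$. So there is a fixed $\delta_0>0$ such that the segments $y_\varepsilon+\delta v_\varepsilon$, $0\le\delta\le\delta_0$, lie in $O\setminus\cW$. By (23) and Corollary \ref{omega}, $N$ and $Q$ are constant on them. In the limit, the spaces at $y_0-\delta e_1$ are $N(\tau_0)$ and $Q(\tau_0)$ for $0<\delta\le\delta_0$.

This conclusion holds for every $\tau$ near $\tau_0$, and by (23) the number $\delta_0$ can be taken locally uniform. Put $z_1=z_0-(\delta,0,\dots,0)$. For small $\delta>0$, Lemma \ref{wall} shows that $j(\tau_0,z_1)$ is invertible. So $\iota$ maps a neighbourhood of $(\tau_0,z_1)$ onto an open subset of $\Omega_x$, on which the spaces are $N(\tau)$ and $Q(\tau)$. This subset meets $\cU_x$, and the test above gives an admissible cone over a smaller ball. Near $(\tau_0,z_0)$, the map $j$ degenerates only on $z^1=0$. Since $j$ degenerates on the boundary of the new cone, that cone contains all $z$ near $z_0$ with $z^1<0$.
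\end{proof}

\begin{proposition}\label{whole}
There is a ball $\mathsf T'\subset\mathsf T$ such that, for every $\tau\in\mathsf T'$:
\begin{enumerate}
\item[(a)] each $G^i(\iota(\tau,z))$ is a quadratic form in $z$ on all of $\R^k\setminus\{0\}$;
\item[(b)] $\ell$ maps $N(\tau)\setminus\{0\}$ onto $N^*(\tau)\setminus\{0\}$;
\item[(c)] $\det j(\tau,\cdot)$ is a nonzero product of real linear forms.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with the first admissible cone. If the closures of the cones found so far do not cover $\R^k$, the boundary of their union contains a wall point whose other side is uncovered. Lemma \ref{cross} then gives a new cone over a smaller ball. For fixed $\tau$, the cones are distinct components of the complement of the hyperplanes in the zero set of $\det j(\tau,\cdot)$. There are at most $d$ such hyperplanes, so the process stops.

On each cone $G^i\circ\iota$ is a quadratic form. Two cones related by Lemma \ref{cross} give the same form, since $G^i$ is smooth at their common wall point. This proves (a).

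By continuity, $\ell$ maps $N(\tau)\setminus\{0\}$ into $N^*(\tau)$. There it is the Legendre map of the norm $F|_{N(\tau)}$, which proves (b).

Let $\Delta_Z$ and $\Gamma_\zeta$ be the tensors of the first chamber. Differentiate the relation $\ell\iota(\tau,z)\in N^*(\tau)$ in $\tau$ and use (7), (8) and (21). This gives $\Gamma_{\ell y}=g_y(\Delta_y\cdot,\cdot)$ for every nonzero $y\in N(\tau)$. Take $\xi$ in the first dual cone. Choose $\zeta$ so that the line $\zeta+\R\xi$ avoids the origin and all faces of codimension at least two of the dual cones. Since $\Gamma_\xi>0$, the space $Q$ is the direct sum of the kernels of the forms $\Gamma_{\zeta+t\xi}$, $t\in\R$. By (21), each nonzero kernel corresponds to the kernel of $j$ at a wall point of an admissible cone. On that kernel, by (18), $j(\tau,z)$ is a linear form in $z$ times a fixed map. In an adapted basis, every column of $j$ is thus a linear form times a fixed vector. This proves (c).
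\end{proof}

\section{Proof of the main theorem}

The following lemma extends the argument of \cite[Lemma 5.1]{MZ} from a fixed family of parallel lines to a moving family of subspaces.

\begin{lemma}\label{rational}
Let $k\ge2$, and let $e_1(\tau),\dots,e_k(\tau)\in\R^n$ be independent vectors depending smoothly on $\tau$ in an open subset of $\R^{n-k}$. Put $\iota(\tau,z)=\sum z^ie_i(\tau)$. Let $G$ be smooth on $\R^n\setminus\{0\}$ and positively homogeneous of degree two. Suppose that $G\circ\iota$ is a quadratic form in $z$ for every $\tau$. Suppose also that, for $\tau=\tau_0$, the Jacobian determinant of $\iota$ is a nonzero product of real linear forms in $z$. Then all third derivatives of $G$ vanish at $\iota(\tau_0,z)$ for every $z\ne0$.
\end{lemma}

\begin{proof}
Denote the Jacobian determinant by $q(\tau,z)$. Where $q\ne0$, the coordinate fields of $\R^n$ pull back to combinations of $\partial_\tau$ and $\partial_z$. Their coefficients are polynomials in $z$, smooth in $\tau$, divided by $q$. So any third derivative of $G$, evaluated at $\iota(\tau_0,z)$, is a polynomial divided by a power of $q(\tau_0,z)$.

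This rational function extends continuously to $\R^k\setminus\{0\}$. Since $k\ge2$, each linear factor of the denominator vanishes on a nontrivial subspace. By continuity the numerator vanishes there too, and the factor cancels. After finitely many cancellations we obtain a polynomial. It is homogeneous of degree $-1$, so it is zero.
\end{proof}

\begin{discussion}
For $k=1$ the only pole is at the origin, where $G$ need not be smooth, and the lemma fails. This is why metrics of rank one are not rigid. In the singular example of the introduction, the pole along the $t$-axis is present.
\end{discussion}

\begin{proof}[Proof of Theorem \ref{main}]
Let $x$ be a point at which $\cU_x$ is dense in $\Omega_x$. The vector $y_1\in\cU_x$ in Section 6 was arbitrary, and the ball $\mathsf T$ may be taken arbitrarily small. By Proposition \ref{whole} and Lemma \ref{rational},
\[
B=0\ \text{ on }N_y\setminus\{0\},\qquad\ell(N_y\setminus\{0\})=N_y^*\setminus\{0\} \tag{24}
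\]
for a dense set of $y\in\cU_x$. Here the full tensor $B$ vanishes at the points indicated. By continuity, (24) holds for all $y\in\Omega_x$. Since these points $x$ are dense, $B=0$ on $\overline{\cU}$ and hence on $\Omega$.

It remains to show that the subspaces $N_y$ cover $T_xM$. The spray is locally quadratic on $\Omega$, and horizontal curves do not leave $\Omega$. Thus parallel translations and curvature fields are locally linear there. Fix a component $\Omega'$ of $\Omega_x$. The flows of the curvature fields preserve $\Omega'$ and agree on it with linear flows. The linear group that they generate preserves $F$ on the open set $\Omega'$. So it is bounded and preserves a Euclidean inner product. Each orbit in $\Omega'$ has constant distance from the complement of $\Omega'$, and its closure is therefore a compact invariant subset of $\Omega'$.

Let $v\in T_xM$ be nonzero, and let $y$ maximize the linear function $\ell v$ on such an orbit closure. Then $\ell v$ annihilates the value at $y$ of every curvature field. Hence $\ell v\in N_y^*$. By (24), $v\in N_y$, and $B$ vanishes at $v$. Thus $B=0$ on a dense set of fibres, and so on $T^\circ M$.
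\end{proof}

\begin{corollary}\label{class}
A Finsler metric $F$ on a closed connected manifold $M$ has nonpositive flag curvature and rank at least two if and only if there is a Riemannian metric $h$ of nonpositive curvature on $M$ with the following properties:
\begin{enumerate}
\item[(a)] the universal cover of $(M,h)$ is a nontrivial Riemannian product, or an irreducible symmetric space of noncompact type and rank at least two;
\item[(b)] $F$ is invariant under the parallel transport of $h$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Szab\'o's theorem \cite{Sz}, the linear connection of a Berwald metric is the Levi-Civita connection of a Riemannian metric $h$. Together with Theorem \ref{main}, this gives (b). Whenever (b) holds, $F$ and $h$ have the same spray. They then have the same Jacobi endomorphisms and the same parallel Jacobi fields. So one of them has nonpositive curvature and rank at least two exactly when the other does. Property (a) follows from the Riemannian theorem \cite{Ba,BS}. Conversely, (a) implies that $h$ has rank at least two.
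\end{proof}

\begin{remark}
Equivalently, a closed non-Berwald Finsler manifold of nonpositive flag curvature always has a geodesic of rank one. By Lemma \ref{green}, such geodesics form an open set.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AZ} H. Akbar-Zadeh, \emph{Sur les espaces de Finsler \`a courbures sectionnelles constantes}, Acad. Roy. Belg. Bull. Cl. Sci. (5) \textbf{74} (1988), 281--322.

\bibitem{Ba} W. Ballmann, \emph{Nonpositively curved manifolds of higher rank}, Ann. of Math. (2) \textbf{122} (1985), 597--609.

\bibitem{BBE} W. Ballmann, M. Brin, and P. Eberlein, \emph{Structure of manifolds of nonpositive curvature. I}, Ann. of Math. (2) \textbf{122} (1985), 171--203.

\bibitem{BBS} W. Ballmann, M. Brin, and R. Spatzier, \emph{Structure of manifolds of nonpositive curvature. II}, Ann. of Math. (2) \textbf{122} (1985), 205--235.

\bibitem{Bo} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969), 277--304.

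\bibitem{BS} K. Burns and R. Spatzier, \emph{Manifolds of nonpositive curvature and their buildings}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{65} (1987), 35--59.

\bibitem{Cr} M. Crampin, \emph{On Landsberg spaces and the Landsberg--Berwald problem}, Houston J. Math. \textbf{37} (2011), 1103--1124.

\bibitem{Eg} D. Egloff, \emph{Uniform Finsler Hadamard manifolds}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{66} (1997), 323--357.

\bibitem{Fe} D. Ferus, \emph{Totally geodesic foliations}, Math. Ann. \textbf{188} (1970), 313--316.

\bibitem{Fo} P. Foulon, \emph{Curvature and global rigidity in Finsler manifolds}, Houston J. Math. \textbf{28} (2002), 263--292.

\bibitem{HI} E. Heintze and H.-C. Im Hof, \emph{Geometry of horospheres}, J. Differential Geom. \textbf{12} (1977), 481--491.

\bibitem{IL} S. Ivanov and A. Lytchak, \emph{Rigidity of Busemann convex Finsler metrics}, Comment. Math. Helv. \textbf{94} (2019), 855--868.

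\bibitem{LL} M. Li and K. Liu, \emph{Fibrewise real-analytic Landsberg metrics in dimension at least four are Berwald}, arXiv:2611.05067.

\bibitem{MZ} J. Mao and L. Zhou, \emph{The rigidity of the closed three-dimensional regular Landsberg metrics}, arXiv preprint, September 2026.

\bibitem{Sh1} Z. Shen, \emph{On $R$-quadratic Finsler spaces}, Publ. Math. Debrecen \textbf{58} (2001), 263--274.

\bibitem{Sh2} Z. Shen, \emph{Differential Geometry of Spray and Finsler Spaces}, Kluwer, Dordrecht, 2001.

\bibitem{Su} H. J. Sussmann, \emph{Orbits of families of vector fields and integrability of distributions}, Trans. Amer. Math. Soc. \textbf{180} (1973), 171--188.

\bibitem{Sz} Z. I. Szab\'o, \emph{Positive definite Berwald spaces. Structure theorems on Berwald spaces}, Tensor (N.S.) \textbf{35} (1981), 25--39.

\bibitem{Wu} W. Wu, \emph{Higher rank rigidity for Berwald spaces}, arXiv:1510.04476.

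\end{thebibliography}
\end{document}
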